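\documentclass{amsart}
\usepackage[a4paper, total={5.6in, 8.4in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Plane curves with prescribed Pl\"ucker characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, with finitely many exceptions, every non-negative solution of Pl\"ucker's equations with non-negative virtual dimension is realised by an irreducible complex plane curve which, together with its dual, has only nodes and cusps. This solves Lefschetz's existence problem, in all large degrees, throughout the range allowed by the count of constants. We also realise the solutions of negative virtual dimension, down to a fixed multiple of the smaller of the degree and the class. In particular, for all large $d$ and all $\kappa\le d(d+3)/4$ there is a curve of degree $d$ whose singularities are exactly $\kappa$ cusps.
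\end{abstract}

\maketitle

\section{Introduction}

The existence of plane curves with given numbers of nodes and cusps is one of the oldest questions in the theory of singular curves. An irreducible curve in the complex projective plane is a Pl\"ucker curve if both it and its dual have only nodes and ordinary cusps. Its degree $d$, class $d^*$, genus $g$ and numbers $\delta$ and $\kappa$ of nodes and cusps are related by Pl\"ucker's equations, and a count of constants predicts that it moves in a family of dimension
\[v=\frac{d(d+3)}{2}-\delta-2\kappa=d+d^*-g+1.\]
In 1913, Lefschetz \cite{Lef} took up the problem of deciding which solutions of these equations belong to actual curves, working under an unproved postulate on the number of conditions imposed by cusps. For nodal curves, existence is governed by the genus formula alone (Severi \cite{Sev}). When there are cusps, the count of constants fails in both directions: Segre \cite{Seg} found families of dimension greater than $v$, and Zariski \cite{Zar} showed that there is no octic with $16$ cusps, although $v=12$ in that case.

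The best general existence theorem is due to Shustin \cite{Shu93,Shu98}, who used patchworking to construct irreducible curves with $\delta$ nodes and $\kappa$ cusps whenever
\[\delta+2\kappa\le \frac{d^2-4d+6}{2},\qquad\text{that is,}\qquad v\ge \frac{7d}{2}-3.\]
This has the correct quadratic term, but leaves a strip of width linear in $d$ undecided. Extremal curves of small genus can be obtained by duality (see \cite{Kul}). Curves with $v<0$ have been constructed by means of coverings (\cite{Hir,CPS}), but these methods give special degrees and do not provide the intermediate numbers of singular points. We refer to \cite{GLS06,GS} for surveys. (The preprint \cite{Nis} asserts existence whenever $\delta=0$ and $v\geq 0$, a statement which is false for cubics and for Zariski's octic.)

Our purpose is to close this gap and to go past the line $v=0$. We show that there is an $\varepsilon>0$ such that all but finitely many non-negative solutions of Pl\"ucker's equations with
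\[v\ge-\varepsilon\min(d,d^*)\]
are realised by Pl\"ucker curves (Theorem \ref{main}). No further restriction is placed on the genus or on the number of cusps, and Zariski's example shows that exceptions do occur. A family of negative virtual dimension cannot be smooth of the expected dimension, so the usual deformation arguments do not apply to it. We work instead with curves invariant under a reflection. These can carry about $d/4$ more cusps than the count of constants allows while their invariant deformations remain unobstructed.

In Section \ref{plucker} we recall how the deformations of a curve and of its dual are described by the same line bundle. Section \ref{symmetric} introduces a regularity condition for invariant curves and shows that it is preserved by partial smoothings, unions and duality. Section \ref{cusps} contains the main construction, which gives regular curves with few nodes and $v\le -d/20$ in every large degree. We pull back a quintic by Chebyshev polynomials, add a bounded number of tangent lines, and select a subset of the singular points by computing the rank of a skew form. Finally, in Section \ref{existence} we combine these curves with their duals to reach all the remaining characters.

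Several ingredients have a history of their own. Chebyshev polynomials were used to produce singular points by Chmutov \cite{Chm}, and coverings branched along tangent lines to produce cusps in \cite{Hir,CPS}. The selection of independent pairs by a skew form is Lov\'asz's approach to matroid parity (see \cite{Lov}). We also use Hirschowitz's Horace method \cite{Hor}, and Bogomolov instability in the manner of \cite{GLS97}.

We work over $\CC$, and all cusps are ordinary. We do not compute $\varepsilon$ or the finite list of exceptions.

\section{Pl\"ucker curves}\label{plucker}

Let $\delta^*$ and $\kappa^*$ be the numbers of nodes and cusps of the dual curve. We write Pl\"ucker's equations as
\begin{equation}\label{eq:plucker}
\begin{aligned}
\kappa&=2d+2g-2-d^*, & \delta&=\tbinom{d-1}{2}-g-\kappa,\\
\kappa^*&=2d^*+2g-2-d, & \delta^*&=\tbinom{d^*-1}{2}-g-\kappa^*.
\end{aligned}
\end{equation}

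\begin{definition}
A triple of integers $(d,d^*,g)$ with $d,d^*\ge2$ and $g\ge0$ is \textbf{admissible} if the four numbers in \eqref{eq:plucker} are non-negative. Its \textbf{virtual dimension} is
\[v=d+d^*-g+1=3d+g-1-\kappa.\]
\end{definition}

Both notions are symmetric in $d$ and $d^*$. An admissible triple has $d^*=d(d-1)-2\delta-3\kappa<d^2$, and likewise $d<(d^*)^2$.

Given a reduced curve $C=\{F=0\}$ of degree $d$, we denote by $Z(C)$ its \textbf{Tjurina scheme}, defined by the partial derivatives of $F$. At a point of type $A_n$, with equation $\eta^2=u^{n+1}$, its ideal is $(\eta,u^n)$, so it has a unique subscheme of each length at most $n$. For any finite subscheme $\Sigma\subset C$, the map $H^i(\cI_\Sigma(d))\to H^i(\cI_\Sigma\cO_C(d))$ is surjective for $i=0$ and bijective for $i=1$.

Suppose that $C$ is irreducible, that $d\ge2$ and that $C$ has only nodes and cusps. Let $\nu\colon\tilde C\to\PP^2$ be its normalisation and $\check\nu\colon\tilde C\to\check\PP^2$ its Gauss map, so that $(\nu,\check\nu)$ is the Legendrian lift of $C$. We set
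\[\cL=\nu^*\cO(1)\otimes\check\nu^*\cO(1),\qquad \deg\cL=d+d^*.\]
The following is classical (cf.\ \cite{DH}). We use the same letters for local lifts of $\nu$ and $\check\nu$ to $\CC^3$ and its dual.

\begin{lemma}\label{bundle}
We have $\cI_{Z(C)}\cO_C(d)=\nu_*\cL$. For an equisingular family of curves through $C$, the derivative $\dot F$ restricts to the section
\begin{equation}\label{eq:section}
s=-\langle\check\nu,\dot\nu\rangle=\langle\dot{\check\nu},\nu\rangle\in H^0(\cL).
\end{equation}
\end{lemma}

\begin{proof}
The ideal $\cI_{Z(C)}\cO_C$ is the maximal ideal at a node and $t^3\CC\{t\}$ at a cusp, so it is an ideal of $\nu_*\cO_{\tilde C}$. It is generated there by a function $h$ with $\nabla F\circ\nu=h\check\nu$, which gives the first claim. The second follows by differentiating $F\circ\nu=0$ and $\langle\check\nu,\nu\rangle=0$ along the family.
\end{proof}

\section{Symmetric deformations}\label{symmetric}

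Let $\sigma(x:y:z)=(x:-y:z)$. Its fixed locus consists of the \textbf{axis} $y=0$ and the \textbf{centre} $o=(0:1:0)$, and two points exchanged by $\sigma$ are called \textbf{conjugate}. A superscript $+$ denotes the invariant part of a vector space. If $S_d$ is the space of forms of degree $d$, then
\begin{equation}\label{eq:dimension}
\dim S_d^+=\lfloor (d+2)^2/4\rfloor=d^2/4+d+O(1).
\end{equation}
Note that $2\dim S_d^+$ exceeds $\dim S_d$ by about $d/2$, whereas two conjugate cusps impose only two conditions on $S_d^+$. This is the source of the negative virtual dimensions.

A reduced curve is \textbf{symmetric} if its equation lies in $S_d^+$. Its multiplicity at $o$ then has the parity of $d$. Near the axis, its equation is a function of $y^2$ and of a coordinate $u$ along the axis. Hence a smooth point on the axis has its tangent through $o$, and a node or a cusp on the axis has the form $y^2=u^2$ or $y^2=u^3$. In particular, if the curve has only nodes and cusps, the only branches tangent to the axis are the cusps lying on it.

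\begin{definition}
Let $C$ be symmetric of degree $d$ and $\Sigma\subseteq Z(C)$ an invariant subscheme. The pair $(C,\Sigma)$ is \textbf{$k$-regular} if $H^1(\cI_{\Sigma'}(d))^+=0$ for every invariant finite scheme $\Sigma'$ with $\Sigma\subseteq\Sigma'\subset C$ and $\deg\Sigma'\le\deg\Sigma+k$. The curve $C$ is \textbf{$k$-regular} if it has only nodes and cusps and $(C,Z(C))$ is $k$-regular.
\end{definition}

The vanishing says that $S_d^+\to H^0(\cO_{\Sigma'}(d))^+$ is surjective. If $(C,\Sigma)$ is $k$-regular, so is $(C,\Sigma_0)$ for every invariant $\Sigma_0\subseteq\Sigma$, since we may replace $\Sigma'$ with $\Sigma'\cup\Sigma$.

\begin{lemma}\label{criterion}
Let $C$ be irreducible and symmetric of degree at least $2$, with only nodes and cusps. If $C$ is $k$-regular, then $H^1(\cL(-D))^+=0$ for every invariant effective divisor $D$ on $\tilde C$ of degree at most $k$. Conversely, if this vanishing holds whenever $\deg D\le 2k$, then $C$ is $k$-regular. In particular, $C$ is $k$-regular if $d+d^*>2g-2+2k$.
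\end{lemma}

\begin{proof}
By Lemma \ref{bundle}, $\nu_*\cL(-D)=\cI_{\Sigma'}\cO_C(d)$ for a scheme $\Sigma'\supseteq Z(C)$ of length $\deg Z(C)+\deg D$. Conversely, a subsheaf of $\nu_*\cL$ of colength $k_p$ at each point $p$ contains $\prod\mathfrak m_p^{k_p}\nu_*\cL$. This sheaf is $\nu_*\cL(-D)$ with $\deg D\le2\sum k_p$, and its $H^1$ surjects onto that of the given subsheaf.
\end{proof}

\begin{lemma}\label{union}
Let $C_1,\dots,C_n$ be $k$-regular curves, none singular at $o$ and at most one passing through $o$. After moving them by general projectivities commuting with $\sigma$, they meet in conjugate pairs of nodes and their union $C$ is $k$-regular.
\end{lemma}

\begin{proof}
These projectivities act transitively on the axis and on the complement of the fixed locus, so the first claim follows from Kleiman's transversality theorem. Multiplication by the equations of the other curves embeds $\bigoplus\cI_{Z(C_i)}\cO_{C_i}(\deg C_i)$ in $\cI_{Z(C)}\cO_C(d)$ with finite colength. An invariant subsheaf of the latter of colength at most $k$ meets each summand in a subsheaf of colength at most $k$. Its $H^1$ is therefore a quotient of a sum of spaces with no invariant part.
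\end{proof}

\subsection{Partial smoothings}
We need to deform points of type $A_n$ into several nodes and cusps. The corresponding strata are singular in general, so we argue with tangent cones.

\begin{proposition}\label{smoothing}
Let $(C,\Sigma)$ be $k$-regular, with $k\ge3$ and $o\notin\Sigma$. Assume that each $p\in\Sigma$ is a point of type $A_{n_p}$, with $n_p\le2$ if $p$ is on the axis, and that $C$ has at worst an ordinary multiple point at $o$. Choose integers $\delta_p,\kappa_p\geq0$, equal at conjugate points, such that
\[\delta_p+2\kappa_p=\deg\Sigma_p,\qquad 2\delta_p+3\kappa_p\le n_p+1.\]
Then there are $k$-regular curves arbitrarily close to $C$ with $\delta_p$ nodes and $\kappa_p$ cusps near each $p\in\Sigma$ and no other singularities. They are irreducible if the components of $C$ are connected to each other through points outside $\Sigma$.
\end{proposition}

\begin{proof}
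Let $F$ be the equation of $C$ and $\Lambda=H^0(\cI_\Sigma(d))^+$. By the Weierstrass preparation theorem, a symmetric curve close to $C$ is given near $p\in\Sigma$ by $\eta^2=W(u)$, where the coordinate $\eta$ and the monic polynomial $W$ of degree $n_p+1$ depend holomorphically on the curve. Its Tjurina ideal there is $(\eta,\gcd(W,W'))$. Consider the polynomials $W=W_1W_2^2W_3^3$, with monic factors, $\deg W_2=\delta_p$ and $\deg W_3=\kappa_p$. They form a closed irreducible set of codimension $\deg\Sigma_p$. For such a $W$, we have $\deg\gcd(W,W')\ge\deg\Sigma_p$, with equality if and only if $W_1W_2W_3$ is square-free, which is when the curve has the required singularities near $p$.

Imposing this closed condition at one point of each orbit gives an analytic germ $\mathcal W\subseteq(S_d^+,F)$. Its codimension is at most $\dim H^0(\cO_\Sigma(d))^+$, so $\dim\mathcal W\ge\dim\Lambda$. The tangent cone of $\mathcal W$ has the same dimension as $\mathcal W$, and each non-zero vector $G$ in it comes from an arc $F_t=F+t^aG+O(t^{a+1})$ in $\mathcal W$ (see \cite{Whi}).

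For small $t\ne0$, the singular points of $C_t=\{F_t=0\}$ move holomorphically, locally in $t$, so $\p_tF_t$ vanishes at all of them. Near $p\in\Sigma$ the multiplicities of the roots of $W$ are constant, so $\gcd(W,W')$ divides $\p_tW$ and $\p_tF_t$ vanishes on $Z(C_t)$ there. Since $t^{1-a}\p_tF_t\to aG$, the form $G$ vanishes on the limit of this part of $Z(C_t)$, which is a subscheme of $Z(C)_p$ of length at least $\deg\Sigma_p$. Thus $G\in\Lambda$, and by dimension the tangent cone is all of $\Lambda$.

We now take $G$ general in $\Lambda$. By $2$-regularity, $G$ does not vanish on a subscheme of $Z(C)_p$ longer than $\Sigma_p$ for $p\in\Sigma$, nor at a singular point $p\ne o$ outside $\Sigma$. Hence $C_t$ has the required singularities away from $o$.

Suppose that $C$ has multiplicity $\mu\ge2$ at $o$. By $3$-regularity, $G$ has a general invariant $1$-jet at $o$. If $d$ is even, then $G(o)\ne0$ and no singular point tends to $o$. If $d$ is odd, the curve $G=0$ is smooth at $o$ and its tangent is not tangent to $C$. Then $C_t$ is smooth at $o$, and singular points tending to $o$ must approach it along this tangent, because they lie on $\p_tF_t=0$. Blow up $o$ and take coordinates $(u,w)$ centred at this direction, with exceptional curve $u=0$. After division by $u$ and by a unit, $F_t$ becomes $u^{\mu-1}+t^aH_t(u,w)$ with $\p_wH_0(0,0)\ne0$. This has no singular points near the origin.

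It follows that $Z(C_t)\to\Sigma$. If $C_t$ failed to be $k$-regular for a sequence $t\to0$, the offending schemes would have a limit point $\Sigma'$ in the Hilbert scheme, with $\Sigma\subseteq\Sigma'\subset C$. The vanishing of $H^1(\cI_{\Sigma'}(d))^+$ is an open condition on invariant schemes, a contradiction. Finally, a splitting of $C_t$ into two curves gives a splitting of $C$, and every common point of the two limits is a limit of singular points of $C_t$, hence lies in $\Sigma$.
\end{proof}

\subsection{Passing to the dual curve}
Regularity also controls the singularities of the dual curve. We regard $\check\PP^2$ as a plane with the involution dual to $\sigma$, which is given by the same matrix.

\begin{proposition}\label{dual}
Let $C$ be an irreducible $k$-regular curve of degree at least $2$, with $k\ge6$. Assume that $C$ is not singular at $o$ and has at most two cusps on the axis. Then $C$ has an arbitrarily small symmetric equisingular deformation which is a $k$-regular Pl\"ucker curve.
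\end{proposition}

\begin{proof}
By regularity, the symmetric equisingular deformations of $C$ form a smooth family, whose tangent space maps onto $H^0(\cL)^+$. As in the previous proof, $k$-regularity is open in this family. We replace $C$ with a general member. Then the singular points of $C^*$ and their branches persist, with the same multiplicities, along the family, and those fixed by $\sigma$ remain fixed.

Let $\lambda$ be a singular point of $C^*$ and $D_\lambda=\sum\mu_ip_i$ the fibre of $\check\nu$ over it, so that $\deg D_\lambda$ is its multiplicity. In an affine chart, $\check\nu=\lambda+O(t^{\mu_i})$ near $p_i$ along the family. By \eqref{eq:section}, every $s\in H^0(\cL)^+$ restricts on $D_\lambda$ to $\langle\dot\lambda,\nu\rangle$. We claim that $\deg D_\lambda\le2$.

If $\lambda$ is not fixed, these restrictions span a space of dimension at most $2$. If there were a divisor $D\le D_\lambda$ of degree $3$, Lemma \ref{criterion} applied to $D+\sigma D$ would give dimension at least $3$.

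If $\lambda$ is a line through $o$, then $\dot\lambda$ has one degree of freedom. A conjugate pair of points of $D_\lambda$ contributes $\mu_i$ to $\dim H^0(\cL|_{D_\lambda})^+$. A fixed point over $o$ contributes $\mu_i/2$, since the branch has odd contact $\mu_i+1$ with its tangent. A fixed point over the axis contributes $\lceil\mu_i/2\rceil$, since a projectivity commuting with $\sigma$ moves it off $\lambda$, giving an invariant section which does not vanish there. Hence, if $\deg D_\lambda\ge3$, there is an invariant $D\le D_\lambda$ of degree at most $4$ with $\dim H^0(\cL|_D)^+=2$. This contradicts Lemma \ref{criterion}.

If $\lambda$ is the axis, then $\deg D_\lambda$ is the number of cusps on the axis. This proves the claim.

Two tangent branches of $C^*$ would be dual to two tangent branches of $C$, which do not exist. A branch of $C^*$ of multiplicity $2$ is not dual to a cusp, so it is dual to an ordinary flex and is itself a cusp. Thus $C^*$ has only nodes and cusps.
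\end{proof}

\begin{corollary}\label{dual regular}
Let $C$ be a $2k$-regular Pl\"ucker curve which misses $o$ and has no cusps on the axis. Then $C^*$ is $k$-regular, misses the centre and has no cusps on the axis.
\end{corollary}

\begin{proof}
The curve $C^*$ is invariant, irreducible and different from the axis, so it is symmetric. The bundle $\cL$ and the action of $\sigma$ on it are the same for $C$ and $C^*$, so Lemma \ref{criterion} gives regularity. The other two conditions are exchanged by duality.
\end{proof}

\begin{corollary}\label{descent}
Let $C_0$ be an irreducible $6$-regular curve of degree $d$ and genus $g_0$, not singular at $o$, with $\kappa_0$ cusps of which exactly two lie on the axis. Then every admissible triple $(d,d^*,g)$ with $g\ge g_0+2$ and $\kappa\le\kappa_0-2$ is realised by a Pl\"ucker curve.
\end{corollary}

\begin{proof}
The curve $C_0$ has at least $\delta+\kappa+2$ singular points. Choose $\lfloor\kappa/2\rfloor$ conjugate pairs of cusps, and an invariant set of $2\lfloor\delta/2\rfloor$ other singular points, avoiding the two cusps on the axis. Add one of these two cusps to the first set if $\kappa$ is odd, and the other to the second set if $\delta$ is odd. Let $\Sigma$ have length $2$ on the first set and length $1$ on the second, and apply Propositions \ref{smoothing} and \ref{dual}.
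\end{proof}

\begin{remark}\label{trivial}
All of the above holds with the identity in place of $\sigma$, omitting the cases which concern the axis and the centre. In that version of Corollary \ref{descent} it is enough that $g\ge g_0$ and $\kappa\le\kappa_0$.
\end{remark}

\section{Curves with many cusps in every degree}\label{cusps}

The goal of this section is the following statement.

\begin{theorem}\label{construction}
Fix $k\ge3$ and $K\ge0$. For all large $d$ and every multiple $\delta$ of $4$ with $0\le\delta\le Kd$, there is an irreducible $k$-regular curve of degree $d$, not singular at $o$, with $\delta$ nodes and with exactly two of its cusps on the axis, such that
\[-\frac{d}{20}-4<v\le-\frac d{20}.\]
\end{theorem}

\subsection{A quintic with five cusps}
Such quintics are classical (see \cite{Gud}). We need one in a suitable position.

\begin{lemma}\label{quintic}
There is a quintic $B=\{F(X,Y)=0\}$, whose singularities are five cusps, with the following properties.
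\begin{enumerate}
\item The lines $\ell_1,\dots,\ell_4$ given by $X=1$, $X=-1$, $Y=1$, $Y=-1$ are tangent to $B$ at ordinary flexes $q_1,\dots,q_4$. Apart from these points, they and the line at infinity are transversal to $B$, and no two of these five lines meet on $B$.
\item Some line $X=X_0$, with $X_0\ne\pm1$, is simply tangent to $B$ at a point $q_0\notin\ell_3\cup\ell_4$, is transversal to $B$ elsewhere, and avoids $q_3$ and $q_4$.
\item No cubic contains $Z(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with the curve $B_0$ defined by
\[H(u,w)=4(u^5+w^5)-15u^2w^2+10uw-3.\]
It is invariant under $u\leftrightarrow w$ and under $(u,w)\mapsto(\zeta u,\zeta^{-1}w)$, where $\zeta=e^{2\pi\sqrt{-1}/5}$, and it is smooth at infinity. We have
\[uH_u-wH_w=20(u^5-w^5),\qquad H(u,u)=(u-1)^3(8u^2+9u+3),\]
and $H(1+t,1-t)=100t^2+O(t^4)$. Hence its singular points are five cusps, the orbit of $(1,1)$, whose tangents are the five mirrors $u=\zeta^jw$.

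If some cubic contained $Z(B_0)$, so would an eigenvector of the rotation. The eigenspaces are spanned by $\{1,uw\}$, $\{u,u^2w\}$, $\{u^2,w^3\}$, $\{u^3,w^2\}$ and $\{w,uw^2\}$. No non-zero element of these has a double zero at $(1,1)$ along $u=w$, which proves (3) for $B_0$.

Setting $a=u+w$ and $b=uw$, we get $H=(20a-15)b^2+(10-20a^3)b+4a^5-3$, with discriminant $80(a^2+a-1)^3$ in $b$. The line $a=3/4$ meets $B_0$ in two distinct affine points, with $b=21/16$, so it is tangent at an ordinary flex at infinity. The same holds for the lines $\ell_j=\{\zeta^ju+\zeta^{-j}w=3/4\}$. These five lines meet in pairs at points with $b=\frac9{32}(3\pm\sqrt5)$, which are therefore not on $B_0$. The points $\ell_1\cap\ell_2$ and $\ell_3\cap\ell_4$ lie on the line $a=-\frac38(3-\sqrt5)$, which meets $B_0$ in five distinct points by the formulas above. Sending this line to infinity and normalising the coordinates gives (1).

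The point $\ell_1\cap\ell_2$ lies on a mirror $\ell$, which is the tangent at a cusp $p$, is transversal to $B_0$ elsewhere and avoids the five flexes. We deform $B_0$ so as to make $\ell$, $\ell_1$ and $\ell_2$ non-concurrent. The curve has genus $1$ and $\deg\cL=10$. Hence its equisingular deformations are unobstructed and $H^0(\cL)$ surjects onto the sections over $3(q_1+q_2+p)$. The velocity of the tangent line at a flex or at a cusp depends only on the section \eqref{eq:section} modulo $t^3$, as one checks on $(t,t^3)$ and $(t^2,t^3)$. So we can move $\ell_1$ arbitrarily, to first order, while fixing $\ell_2$ and $\ell$.

Let $B$ be such a deformation. Properties (1) and (3) are open. Projection from $\ell_1\cap\ell_2$ had ramification index $3$ at $p$. On $B$ it has index $2$ at the cusp, so it is also simply ramified at a nearby smooth point $q_0$. The tangent at $q_0$ is close to $\ell$ and has only three intersections with $B$ near $p$. It therefore misses the cusp and satisfies (2).
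\end{proof}

Write $q_1=(1,\beta_1)$, $q_2=(-1,\beta_2)$, $q_3=(\beta_3,1)$ and $q_4=(\beta_4,-1)$, where $\beta_\alpha\ne\pm1$. Let $V$ be the space of quartics containing $Z(B)$. It contains the space $J$ of polars, spanned by $F_X$, $F_Y$ and $F_\infty=5F-XF_X-YF_Y$. For $f\in V$, let $a_\alpha(f)$ be its value at $q_\alpha$ and $b_\alpha(f)$ its derivative at $q_\alpha$ along $\ell_\alpha$, with respect to $Y$ if $\alpha=1,2$ and to $X$ if $\alpha=3,4$. We set $V_\alpha=\ker a_\alpha\cap\ker b_\alpha$.

\begin{lemma}\label{linear}
We have $\dim V=5$, $\dim V_\alpha=3$ and $J\cap V_\alpha=J\cap\ker a_\alpha$. Any three of the $a_\alpha$ restrict to a basis of $J^*$. For $\alpha\ne\alpha'$, the space $V_\alpha\cap V_{\alpha'}$ is spanned by an element $s_{\alpha\alpha'}\in J$, and the images of the $V_\alpha$ in $V/J$ are four distinct lines.
\end{lemma}

\begin{proof}
By (3), the scheme $Z(B)$, of length $10$, imposes independent conditions on cubics, hence on quartics. The polar of a point passes through $q_\alpha$ exactly when the point lies on $\ell_\alpha$, and it is then tangent to $\ell_\alpha$ because $q_\alpha$ is a flex. No three of the $\ell_\alpha$ are concurrent, which gives the statement on $J^*$. The elements of $V_\alpha\cap V_{\alpha'}$ give sections of a line bundle of degree $20-15-4=1$ on the elliptic curve $\tilde B$. So this space is spanned by the polar of $\ell_\alpha\cap\ell_{\alpha'}$. It follows that $\dim V_\alpha=3$ and $V_\alpha+V_{\alpha'}=V$, which gives the rest.
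\end{proof}

\subsection{Selecting the singular points}
Fix $r\ge6$, let $m$ be a large multiple of $4$ and put $d=5m+r$. In the rest of this section, implied constants may depend on $r$ and $k$. Let $T_n$ be the Chebyshev polynomials, $T_n(\cos\theta)=\cos n\theta$, and let $C_m$ be the curve of degree $5m$ with affine equation
\[\Phi(x,y)=F(T_m(x),T_m(y)).\]
By Lemma \ref{quintic}, the singular points of $C_m$ are the following cusps. There are $5m^2$ \textbf{inner cusps}, over the cusps of $B$. There are also \textbf{cusps of type $\alpha$}, over $q_\alpha$, which lie on the lines of critical points mapping to $\ell_\alpha$. Having only cusps, $C_m$ is irreducible. The axis contains $m$ cusps of type $3$, since $T_m(0)=1$.

Let $C$ be the union of $C_m$, the four lines $x=\pm1$, $y=\pm1$, and $r-4$ lines $x=x_n$ with $T_m(x_n)=X_0$. It is symmetric of degree $d$. Each line $x=\pm1$ contains $m$ points of type $A_5$ over $q_1$, each line $y=\pm1$ contains $m$ such points over $q_3$, and each line $x=x_n$ contains $m$ tacnodes over $q_0$. None of these points is on the axis, and the added lines contain no cusps of $C_m$. At $o$ there is an ordinary multiple point.

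To \textbf{mark} a cusp, a tacnode or an $A_5$ point means to impose the length $2$ subscheme of $Z(C)$ at it and at its conjugate. Except at the inner cusps, this subscheme lies on the vertical or horizontal line through the point just described. Marking a point off the axis imposes two conditions on $S_d^+$.

\begin{proposition}\label{selection}
There is an invariant $\Sigma\subset Z(C)$, disjoint from the axis, which has length $2$ at some of the cusps, length $2$ at $(r-4)m/2$ tacnodes, length $2$ or $4$ at the $A_5$ points and no other support, such that
\[h^0(\cI_\Sigma(d))^+\le m+O(1),\qquad h^1(\cI_\Sigma(d))^+=O(1).\]
\end{proposition}

\begin{proof}
\emph{Step 1: the inner cusps.} The polynomials
\[u_{ij}=T_i(x)T_j(y)/y\qquad(0\le i<m,\ 0<j<m,\ j\text{ odd})\]
are a basis of $\CC[x,y^2]$ over $\CC[X,Y]$, where $X=T_m(x)$ and $Y=T_m(y)$. Comparing leading monomials, $G=\sum u_{ij}f_{ij}(X,Y)$ has degree at most $d$ if and only if $i+j-1+m\deg f_{ij}\le d$ for all $i,j$.

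Mark all the inner cusps. This amounts to asking that every $f_{ij}$ vanish on $Z(B)$. These conditions are independent, since every $f_{ij}$ may be an arbitrary cubic. Their solution space contains, with codimension $O(1)$, the space
\[M=\{G:\ f_{ij}\in V\text{ if }i+j\le m+r+1,\ f_{ij}=0\text{ otherwise}\}=U\otimes V.\]
Here $U$ consists of the polynomials even in $y$, of degree less than $m$ in each variable and of total degree at most $m+r$. We extend $a_\alpha,b_\alpha$ to maps $M\to U$.

\emph{Step 2: the points over $q_1$ and $q_3$.} The lines over $\ell_1$ are $x=\cos(2\pi l/m)$, for $0\le l\le m/2$. On each of them,
\[G\equiv a_1(G)+(T_m(y)-\beta_1)\,b_1(G)\pmod{(T_m(y)-\beta_1)^2}.\]
Order these lines, starting with $x=\pm1$. On a given line, the elements of $U$ which vanish on the previous lines restrict to all even polynomials in $y$ up to some degree. Let $n\le m/2$ be the dimension of this space, and mark $n$ conjugate pairs of points over $q_1$ on the line. By induction on the lines, these $2n$ conditions force first $a_1(G)$, and then $b_1(G)$, to vanish on the line. They are therefore independent of each other and of the previous ones.

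We proceed in the same way with the pairs of lines $y=\pm\cos(2\pi l/m)$, for $0\le l<m/4$, starting with $y=\pm1$ and using $a_3,b_3$. The axis is not among them. Since $a_1,b_1,a_3,b_3$ are independent on $V$, all the conditions of this step are independent on $M$. Note that all the $A_5$ points have been marked.

On the lines just used, $T_{m-n}=T_n$, and the $T_n$ with $n\le m/2$ which occur in $G$ are linearly independent. Hence the solution space $M'\subset M$ is defined by
\[f_{ij}+f_{m-i,j}\in V_1,\qquad f_{ij}+f_{i,m-j}\in V_3,\]
where $f_{mj}=0$. It is the direct sum of \textbf{blocks} $M_{ij}$, for $0\le i\le m/2$ and odd $j<m/2$, in which only the coefficients with indices in $\{i,m-i\}\times\{j,m-j\}$ may be non-zero.

\emph{Step 3: the cusps of types $2$ and $4$.} At a cusp $p$ of type $2$, the two conditions are the value $\lambda_p$ of $yG$ and its derivative $\mu_p$ with respect to $Y$ along the vertical line. Let $\omega_2=\sum\lambda_p\wedge\mu_p$, summed over these cusps, and define $\omega_4$ likewise, using $X$ along the horizontal lines. Conjugate points give equal terms. If a linear combination of $\omega_2$ and $\omega_4$ has rank $2\rho$ on $M'$, then its $\rho$-th exterior power is non-zero. Expanding this power, we find $\rho$ conjugate pairs of cusps whose $2\rho$ conditions are independent on $M'$. So we compute the rank of a general combination.

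The cusps in question lie on the lines given by the $m/2$ roots of $T_{m/2}$. At these roots $T_{m-n}=-T_n$, and $T_0,\dots,T_{m/2-1}$ are orthogonal for the counting measure. Moreover, for $\beta\ne\pm1$, $0\le n<m$ and $0<n'<m$, averaging over the angles $\varphi+2\pi l/m$ gives
\[\frac2m\sum_{T_m=\beta}T_nT_{n'}=[n=n']+\beta\,[n+n'=m],\qquad
\frac2m\sum_{T_m=\beta}T_n\frac{dT_{n'}}{dT_m}=\frac{n'}m\,[n+n'=m],\]
where a bracket is $1$ if the equality holds and $0$ otherwise. It follows that the blocks are mutually orthogonal for both forms.

We disregard the $O(1)$ blocks with $i+j\ge m-r-1$ or $i+j\le r+1$. In the other blocks, $f_{m-i,m-j}=0$. If $i=m/2$, the block is $V_1\cap V_3$ and has dimension $1$. If $i<m/2$, write $(f,f',f'')=(f_{ij},f_{m-i,j},f_{i,m-j})$, so that the block is defined by
\[f+f'\in V_1,\qquad f''\in V_1,\qquad f+f''\in V_3,\qquad f'\in V_3,\]
together with $f'=0$ if $i-j<-r-1$ and $f''=0$ if $i-j>r+1$. Let $\mathbf a,\mathbf b\in\CC^2$ be the values of $a_2,b_2$ on the pair $(f-f',f'')$. Up to a non-zero factor, the formulas above give
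\begin{equation}\label{eq:omega}
\omega_2(G,\hat G)=\mathbf a^{T}S\,\hat{\mathbf b}-\mathbf b^{T}S\,\hat{\mathbf a}+\frac{m-2j}{m}\det(\mathbf a,\hat{\mathbf a}),
\qquad S=\begin{pmatrix}1&\beta_2\\ \beta_2&1\end{pmatrix}.
\end{equation}
The same formula gives $\omega_4$, with $a_4,b_4,\beta_4,i$ and the pair $(f-f'',f')$. We use the fact that a general combination of two skew forms has rank at least the rank of one plus the rank of the other on its kernel.

(a) If $i-j<-r-1$, the block is given by $f+f''\in V_1\cap V_3$ and $f-f''\in V_1$, and has dimension $4$. The form $\omega_4$ has rank $2$, with kernel spanned by $(f,f'')=(s_{13},s_{13})$ and $(s_{14},-s_{14})$. Since $(1,1)S(1,-1)^T=0$, the value of \eqref{eq:omega} on these two vectors is
\[-2\,\frac{m-2j}{m}\,a_2(s_{13})\,a_2(s_{14}),\]
which is non-zero by Lemma \ref{linear}. So the general combination is non-degenerate.

(b) If $i-j>r+1$, the same argument applies with the two variables exchanged.

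(c) If $|i-j|\le r+1$, the block has dimension $7$. Let $N$ be its subspace where $f-f'$ and $f''$ lie in $V_2$. On $N$ we have $f''\in V_1\cap V_2\subset J$. Modulo $J$, the elements $f$ and $f'$ then lie in the line given by $V_3$, their sum in that given by $V_1$ and their difference in that given by $V_2$. So $f,f'\in J$. Inside $J^3$, the space $N$ is obtained by choosing $f''\in\ker a_1\cap\ker a_2$ and $f'\in\ker a_3$, which determine $f$ through $a_1,a_2,a_3$. Hence $\dim N=3$. As $S$ is invertible, $\omega_2$ has rank $4$ and kernel $N$.

On $J$, the functional $b_4$ is a multiple of $a_4$. So $\omega_4|_N$ is a non-zero multiple of $a_4(f-f'')\wedge a_4(f')$. In the basis $F_X,F_Y,F_\infty$, the functionals $a_1,\dots,a_4$ are proportional to
\[(1,0,-1),\qquad(1,0,1),\qquad(0,1,-1),\qquad(0,1,1).\]
It follows that $a_4(f-f'')$ and $a_4(f')$ vanish simultaneously on $N$ only on the line spanned by $(f,f',f'')=(F_\infty,F_X,F_Y)$. Thus the general combination has corank $1$. Let $G_{ij}$ be the polynomial given by this vector. It satisfies the conditions at every cusp of type $2$ or $4$.

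Let $\mathcal K$ be the span of the $G_{ij}$, so that $\dim\mathcal K=(2r+3)m/4+O(1)$. There are $m/4$ blocks with $i=m/2$. We can therefore mark cusps of types $2$ and $4$ so that all conditions imposed so far are independent, and their solution space in $S_d^+$ contains $\mathcal K$ with codimension at most $m/4+O(1)$.

\emph{Step 4: the added lines.} Put $x=\cos\theta$ and $y=\cos\varphi$. Using $\cos(m-i)\theta-\cos i\theta\cos m\theta=\sin i\theta\sin m\theta$, we find for $G=\sum c_{ij}G_{ij}$ that
\begin{equation}\label{eq:field}
yG=5h\,\Phi-\frac1m\left(\xi\,\Phi_\theta+\xi'\,\Phi_\varphi\right),
\end{equation}
where
\[h=\sum c_{ij}\cos i\theta\cos j\varphi,\quad \xi=\sum c_{ij}\sin i\theta\cos j\varphi,\quad \xi'=\sum c_{ij}\cos i\theta\sin j\varphi.\]
Let $c(z,w)=\sum c_{ij}z^iw^j$. Since $j$ is odd and less than $m/2$, a combination of the $\cos j\varphi$, or of the $\sin j\varphi$, is zero if it vanishes at $m/4$ conjugate pairs of values $y\ne0,\pm1$.

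Mark $m/4$ conjugate pairs of tacnodes on each line $x=x_n=\cos\theta_n$. At such a point $\Phi_\theta\ne0$, while along the line $\Phi_\varphi$ has a simple zero and $\Phi$ a double zero. By \eqref{eq:field}, the conditions force first $\xi$, and then $\xi'$, to vanish on the line. This means that $c$ vanishes for $z=e^{\pm\sqrt{-1}\,\theta_n}$.

Next, raise the length from $2$ to $4$ at $m/4$ conjugate pairs of $A_5$ points on $x=1$. Near such a point we take coordinates $u=1-x$ and $\eta=\eta(y)$ in which $\Phi$ is a unit times $u-\eta^3$. The scheme of length $4$ has ideal $\mathfrak a=(2u-\eta^3,\eta^4)$. Modulo $\mathfrak a$, both $\Phi$ and $u\Phi_u$ are non-zero multiples of $\eta^3$, the derivative $\Phi_\eta$ is a unit times $\eta^2$, and $u\eta=u^2=0$. Moreover,
\[\xi\,\p_\theta=\Big(2u\sum i\,c_{ij}\cos j\varphi+O(u^2)\Big)\p_u.\]
The coefficient of $\eta^2$ in \eqref{eq:field} shows that $\xi'$ vanishes at the chosen points, so $\sum_ic_{ij}=0$ for all $j$. Then $h$ and $\xi'$ are divisible by $u$, and their terms lie in $\mathfrak a$. The coefficient of $\eta^3$ now gives $\sum_i i\,c_{ij}=0$ for all $j$. Thus $(z-1)^2$ divides $c$.

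We do the same on $x=-1$, and at $m/2$ points of $y=1$ together with their conjugates. In the latter case we use that a combination of the $\cos i\theta$, or of the $\sin i\theta$, with $i<m/2$ is zero if it vanishes at $m/2$ values $x\neq\pm1$. Since $c$ is odd in $w$, we conclude that it is divisible by
\[(z^2-1)^2(w^2-1)^2\prod_{n=1}^{r-4}(z^2-2x_nz+1).\]
Give $z^iw^j$ the weight $i-j$. The extreme weights of this divisor differ by $2r$, while those of $c$ lie in $[-r-1,r+1]$. So only three weights can occur in the quotient, which is odd in $w$ and of degree less than $m/2$ in $w$. The solutions in $\mathcal K$ therefore form a space of dimension at most $3m/4$.

This step has added $(r-4)m/2+m+m=rm/2$ conditions, and their rank on $\mathcal K$ is at least $\dim\mathcal K-3m/4=rm/2-O(1)$. Hence $h^1(\cI_\Sigma(d))^+=O(1)$ and $h^0(\cI_\Sigma(d))^+\le m/4+3m/4+O(1)$.
\end{proof}

\subsection{Regularity}
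We now show that regularity can be achieved by discarding very few points. The reason is that every linear relation among the conditions involves many cusps.

\begin{lemma}\label{small}
Let $\Sigma'$ be a finite scheme. Assume that, outside $O(1)$ points at which it has length $O(1)$, it is contained in $\Sigma$ and contains fewer than $m^2$ cusps. Then $H^1(\cI_{\Sigma'}(d))=0$ for large $m$.
\end{lemma}

\begin{proof}
If a line meets a finite scheme in length at most $n+1$, the vanishing of $H^1$ in degree $n$ follows from that of the residual scheme in degree $n-1$. We apply this to the $r$ added lines, then again to $x=\pm1$ and $y=\pm1$, and then to $O(1)$ general lines through the exceptional points. Each of these lines meets the scheme in length at most $3m+O(1)$. We are left with a subscheme of $Z(C_m)$ of length less than $2m^2$, in degree $n=5m-O(1)$.

Suppose that its $H^1$ is non-zero, and let $\Sigma''$ be a minimal subscheme with this property, of length $N<2m^2$. It is a local complete intersection with the Cayley--Bacharach property, so there is a locally free extension $0\to\cO\to\mathcal E\to\cI_{\Sigma''}(n+3)\to0$ (see \cite{Laz}). Since $(n+3)^2>4N$, Bogomolov's theorem gives a saturated subsheaf $\cO(n+3-t)\subset\mathcal E$ with $2t<n+3$. Hence $\Sigma''$ lies on a curve of degree $t$, and $t(n+3-t)\le N$.

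This curve does not contain $C_m$. It meets a cusp with multiplicity at least $2$ if it passes through it, and at least $3$ if it contains its Tjurina scheme. By B\'ezout's theorem, $3N/2\le5mt$. Thus $n+3-t\le10m/3$, so $t\ge5m/3-O(1)$ and $N\ge t^2>2m^2$, a contradiction.
\end{proof}

\begin{lemma}\label{hitting}
For fixed $k$, the pair $(C,\Sigma)$ becomes $k$-regular after deleting $O(\log m)$ points from $\Sigma$.
\end{lemma}

\begin{proof}
Deleting an orbit involved in a linear relation lowers $h^1(\cI_\Sigma(d))^+$. After $O(1)$ deletions, we may therefore assume that this number is zero. Choose $G_1,\dots,G_N\in S_d^+$ restricting to a basis of $H^0(\cO_\Sigma(d))^+$, each basis element being supported on a single orbit.

Consider an invariant set $\mathcal T$ of at most $k$ points and a non-trivial invariant relation $\sum\phi_p=0$ among functionals on $S_d$. Here $\phi_p$ is a differential operator of order less than $k+4$ at $p$ if $p\in\mathcal T$, and factors through $\cO_{\Sigma,p}$ otherwise. Call the set of $p\notin\mathcal T$ with $\phi_p\ne0$ the support of the relation. By Lemma \ref{small}, every support contains at least $m^2$ cusps.

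Let $\psi=\sum_{p\in\mathcal T}\phi_p$. An orbit of $\Sigma$ outside $\mathcal T$ is in the support if and only if $\psi(G_n)\ne0$ for one of the corresponding $G_n$. Each $\psi(G_n)$ is a polynomial of degree at most $d+1$ in $e=O(1)$ variables, namely the homogeneous coordinates of the points of $\mathcal T$ and the coefficients of $\psi$. By \cite{RBG}, $N$ polynomials of degree at most $D$ in $e$ variables have at most $\binom{ND+e}{e}$ zero patterns. There are also $m^{O(1)}$ possibilities for $\mathcal T\cap\Sigma$. Hence there are only $m^{O(1)}$ supports.

The curve $C_m$ has fewer than $7m^2$ cusps, so $l$ random cusps of $\Sigma$ miss a given support with probability at most $(6/7)^l$. Thus some set of $O(\log m)$ cusps meets every support. Delete it, together with its conjugate. A scheme violating $k$-regularity would now give a relation as above whose support avoids the deleted points, which is impossible.
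\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
Write $d=5m+r$, with $4\mid m$ and $5K+10\le r<5K+30$. Take $\Sigma$ from Proposition \ref{selection} and make it $(k+4)$-regular by Lemma \ref{hitting}. Adding the Tjurina schemes of two cusps on the axis, we obtain a $k$-regular pair. By \eqref{eq:dimension},
\[\deg\Sigma\ge2\big(\dim S_d^+-m\big)-O(\log m)=\frac{d^2}{2}+\frac{8d}{5}-O(\log d).\]
For large $d$, this exceeds $d^2/2+31d/20$. We delete conjugate pairs of cusps until $\deg\Sigma$ lies in $[d^2/2+31d/20,\ d^2/2+31d/20+4)$.

The scheme $\Sigma$ still contains $(r-4)m/2-O(\log m)\ge Kd/2$ tacnodes. We apply Proposition \ref{smoothing} with $(\delta_p,\kappa_p)=(2,0)$ at $\delta/2$ of them, and with $(\delta_p,\kappa_p)=(0,\frac12\deg\Sigma_p)$ at all other points of $\Sigma$. The resulting curve is irreducible, since each added line meets $C_m$ outside $\Sigma$. It has $\delta+2\kappa=\deg\Sigma$, which gives the bounds on $v$.
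\end{proof}

\section{Existence of Pl\"ucker curves}\label{existence}

We now assemble curves of all genera from the four kinds of $6$-regular curves in Table \ref{blocks}.

Apply Theorem \ref{construction} with $k=12$, $K=0$ and a large even degree $e$, and smooth the two cusps on the axis. By Proposition \ref{dual}, we obtain a $12$-regular Pl\"ucker curve $P$ which misses $o$ and has no cusps on the axis. Its class is $e^*=e^2/4+O(e)$. We fix $e\ge20$ so large that $v(P)\le-3$ and $e^*\ge e+5$, and write $\gamma-1$ for the genus of $P$. By Corollary \ref{dual regular}, $P^*$ is $6$-regular.

For even $l\ge10$, the curve $T_{l-1}(x)=T_l(y)$ is symmetric, misses $o$ and has only nodes. It is rational, being parametrised by $(T_l(t),T_{l-1}(t))$, and it is $12$-regular by Lemma \ref{criterion}. We deform it to a Pl\"ucker curve and let $R_l$ be the dual curve.

Finally, let $Q_{n,\delta'}$ be the curve of degree $n\ge n_0$ with $\delta'$ nodes given by Theorem \ref{construction} for $k=6$ and $K=2e$. From now on, implied constants depend only on these fixed data.

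\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ccccc}
Curve & Degree & Class & Genus & $v$\\
\hline\hline
$Q_{n,\delta'}$ & $n$ & $v+g-n-1$ & $\frac14n^2-\frac{91}{40}n-\frac12\delta'+O(1)$ & $\le -n/20$\\
$P$ & $e$ & $e^*$ & $\gamma-1$ & $\le-3$\\
$P^*$ & $e^*$ & $e$ & $\gamma-1$ & $\le-3$\\
$R_l$ & $2l-2$ & $l$ & $0$ & $3l-1$\\
\end{tabular}
\medskip
\caption{The curves used in the proof of Theorem \ref{main}.}\label{blocks}
\end{table}

To \textbf{attach} copies of $P$, $P^*$ or $R_l$ to $Q_{n,\delta'}$, we form their union as in Lemma \ref{union} and smooth one conjugate pair of nodes between each copy and $Q_{n,\delta'}$. By Proposition \ref{smoothing}, the result satisfies the hypotheses of Corollary \ref{descent}. Attaching a curve with invariants $(d_1,d_1^*,g_1,v_1)$ adds
\begin{equation}\label{eq:attach}
(d_1,\ d_1^*+4,\ g_1+1,\ v_1+2)
\end{equation}
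to the degree, class, genus and virtual dimension.

\begin{theorem}\label{main}
There is an $\varepsilon>0$ such that all but finitely many admissible triples $(d,d^*,g)$ with
\[d+d^*-g+1\ge-\varepsilon\min(d,d^*)\]
are the degree, class and genus of an irreducible Pl\"ucker curve.
\end{theorem}

\begin{proof}
Take $\varepsilon=1/(2e^*)$. By duality, we may assume that $d\le d^*$. Only finitely many admissible triples have a given $d$, so we may also assume that $d$ is large.

Let $g_{\max}$ be the genus of $Q_{d,0}$. If $g\ge g_{\max}+2$, then $\kappa\le\binom{d-1}2-g$ is at most the number of cusps of $Q_{d,0}$ minus $2$, and Corollary \ref{descent} applies. For the other genera, we consider three families of curves $C_0$ of degree $d$, and denote their invariants by $d_0^*$, $g_0$, $\kappa_0$ and $v_0$. We say that a family \emph{covers} an interval if every point of the interval is within $O(1)$ of one of its genera.

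(i) Attach $j$ copies of $P$ to $Q_{n,\delta'}$, where $n=d-je\ge n_0$. By \eqref{eq:attach}, $v_0\le-n/20-j\le-d/e$. For $\delta'=0$, increasing $j$ by one lowers the genus by at most $en/2+O(1)$. For fixed $j$, letting $\delta'$ run up to $2en$ lowers it by $en+O(1)$, in bounded steps. For the largest $j$, the genus is $\gamma d/e+O(1)$. So this family covers $[\gamma d/e,\,g_{\max}]$.

(ii) Attach $j$ copies of $P$ and $j^*$ copies of $P^*$ to $Q_{n,0}$, where $j^*$ runs from $0$ to its largest possible value and $j$ is chosen so that $n_0\le n<n_0+e$. Then $g_0=(j+j^*)\gamma+O(1)$ and $v_0\le-j-j^*\le-d/e^*+O(1)$. This family covers $[\gamma d/e^*,\,\gamma d/e]$.

(iii) Attach $j^*$ copies of $P^*$ and one $R_l$ to $Q_{n,0}$, where $n_0\le n<n_0+4$ and $l$ are determined by $d=n+j^*e^*+2l-2$. Then $g_0=j^*\gamma+O(1)$, so this family covers $[0,\,\gamma d/e^*]$. By \eqref{eq:attach} and the inequality $e^*\ge e+5$,
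\[d-d_0^*\ge j^*+l-O(1)\ge d/e^*-O(1).\]

It follows that there is a constant $g_{\min}$ such that, for $g_{\min}\le g<g_{\max}+2$, one of these curves has $2\le g-g_0=O(1)$. In cases (i) and (ii),
\[\kappa_0-\kappa=(v-v_0)-(g-g_0)\ge\frac{d}{2e^*}-O(1).\]
In case (iii), since $d^*\ge d$,
\[\kappa_0-\kappa=(d^*-d_0^*)-2(g-g_0)\ge\frac d{e^*}-O(1).\]
Both quantities are at least $2$ for large $d$, and Corollary \ref{descent} realises the triple.

It remains to treat $g<g_{\min}$, for which we use Remark \ref{trivial}. Take the general union of some $R_l$ and a nodal rational curve of degree between $10$ and $13$, of total degree $d$. Both are $6$-regular for the trivial group, by Lemma \ref{criterion}. Smoothing one of their intersection points gives a $6$-regular rational curve with $3d/2-O(1)$ cusps. As $d^*\ge d$, we have $\kappa\le d+2g-2=d+O(1)$, so the triple is realised in this case too.
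\end{proof}

\begin{corollary}
For all large $d$ and every integer $\kappa$ with $0\le\kappa\le d(d+3)/4+\varepsilon d/2$, there is an irreducible plane curve of degree $d$ with exactly $\kappa$ cusps and no other singularities.
\end{corollary}

\begin{proof}
Set $\delta=0$. For large $d$, we have $g\ge0$ and $d^*=d(d-1)-3\kappa\ge d$. By \eqref{eq:plucker}, $\kappa^*=\kappa+3(d^*-d)$ and $\delta^*=(d^*-d)(d^*+d-9)/2$ are non-negative. So the triple is admissible, and $v\ge-\varepsilon d$.
\end{proof}

\begin{example}
The triple $(8,8,5)$ is admissible, with $\delta=0$, $\kappa=16$ and $v=12$, and it is not realised by \cite{Zar}. Hence the finite set of exceptions in Theorem \ref{main} is not empty, even in the range $v\ge0$.
\end{example}

\end{document}
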